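\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}

\title[Sharp quasi-invariance for the energy critical NLS]{The sharp threshold for quasi-invariance of Gaussian measures under the $3d$ energy critical nonlinear Schr\"odinger equation}
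\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing quintic Schr\"odinger equation on $\T^3$ with data distributed according to the Gaussian measure $\mu_s$ with Cameron--Martin space $H^s$. We prove that $\mu_s$ is quasi-invariant for all $s>\frac52$, which is the whole range of finite energy data. This was known for $s\geq10$. We also show that the true threshold is $s=2$. For $s>2$ the flow preserves null sets as long as it exists, while for $\frac32<s\leq2$ it makes the measure singular immediately.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
The Gibbs measure of a Hamiltonian PDE describes random data of one fixed, low regularity. To treat smoother data, Tzvetkov \cite{Tz} asked whether the flow preserves the null sets of the Gaussian measure $\mu_s$ with Cameron--Martin space $H^s$. If so, $\mu_s$ is called quasi-invariant, and every almost sure property of the data holds at each later time.

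For the defocusing nonlinear Schr\"odinger equation (NLS) on $\T^d$, the answer depends on the dimension. For the quintic equation on $\T$, Planchon, Tzvetkov and Visciglia \cite{PTV} treated even integers $s$, and Knezevitch \cite{Kn1,Kn2} reached $s>\frac9{10}$. On $\T^2$, quasi-invariance for $s>2$ was proved independently by Sun and Tzvetkov \cite{ST2} and by Tolomeo and Visciglia \cite{TV}. In the opposite direction, Coe \cite{Coe} recently found a dimensional obstruction, which makes the evolution singular for the energy critical equation on $\T^4$.

On $\T^3$, Sun and Tzvetkov \cite{ST} proved quasi-invariance for the energy critical equation when $s\geq10$. To our knowledge this range has not been improved. They asked whether the result holds for all $s>\frac52$, and whether it holds for some $s<\frac52$, where the flow must be constructed by probabilistic means. We answer the first question. We also determine the exact threshold below $\frac52$, on the interval of existence of the solutions.

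\subsection{Main results}
Consider
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^4u,\qquad (t,x)\in\R\times\T^3,\qquad \T^3=\R^3/(2\pi\Z)^3.
\end{equation}
As in \cite{ST}, $\mu_s$ is the law of
\[
u_0=\sum_{k\in\Z^3}\frac{g_k}{\sqrt{w(k)}}\,e^{ik\cdot x},\qquad w(k)=1+|k|^{2s},
\]
where the $g_k$ are independent complex Gaussians with $\E|g_k|^2=1$. The energy of $u_0$ is finite almost surely if $s>\frac52$, and infinite almost surely otherwise. For $s>\frac52$ the flow $\Phi(t)$ is therefore globally defined, by the theorem of Ionescu and Pausader \cite{IP}.

\begin{thm}\label{thm1}
Let $s>\frac52$. Then $\Phi(t)_*\mu_s\ll\mu_s\ll\Phi(t)_*\mu_s$ for every $t\in\R$.
\end{thm}

For rougher data, a \emph{solution} on $[0,t]$ means a function in $C([0,t];L^2)\cap L^4([0,t];L^\infty)$ satisfying Duhamel's formula. Gronwall's inequality in $L^2$ shows that it is unique. Let $D_t\subset L^2$ be the set of data having a solution on $[0,t]$, or on $[t,0]$ if $t<0$. This is a countable union of closed sets, and $\Phi(t):D_t\to D_{-t}$ is a Borel bijection. We write $C^\sigma=B^\sigma_{\infty,\infty}$.

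\begin{thm}\label{thm2}
Let $s>\frac32$ and $\nu_t=\Phi(t)_*(\mathbf 1_{D_t}\mu_s)$.
\begin{enumerate}
\item[(i)] $\mu_s(D_t)\to1$ as $t\to0$. For every $t$ and almost every $u_0\in D_t$, the solution is bounded in $C^\sigma$ between the times $0$ and $t$, for all $\sigma<s-\frac32$.
\item[(ii)] If $s>2$, then $\nu_t$ and $\mathbf 1_{D_{-t}}\mu_s$ are mutually absolutely continuous for every $t\in\R$.
\item[(iii)] If $s\leq2$, then $\nu_t$ and $\mu_s$ are mutually singular for every $t\notin\pi\Z$.
\end{enumerate}
\end{thm}

Theorem \ref{thm1} follows from (ii), because $\mu_s(D_t)=1$ when $s>\frac52$. We do not prove that $\mu_s(D_t)=1$ for $s\leq\frac52$. Almost sure global existence below the energy space remains open, and it is all that is missing to extend Theorem \ref{thm1} to $s>2$. Our proof gives a logarithmic modulus of absolute continuity, see \eqref{modulus}, but no $L^p$ bound on the density. Unlike \cite{ST}, we use the arithmetic of the standard torus.

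The threshold has a simple origin. At frequency $N$ there are about $N^4$ resonant triples $(k,l,k+l)$ with $k\cdot l=0$. The flow creates in each of them a cubic correlation of relative size $N^{-s}$. Together these correlations can be detected exactly when the dyadic sum $\sum_NN^{4-2s}$ diverges.

The proof of (ii) uses no modified energy. We differentiate the truncated flow with respect to the truncation rather than time. This produces a Hamiltonian vector field, whose Gaussian divergence is the derivative of its Hamiltonian along a rotation of the phases of the $g_k$. That operation is diagonal in the Hermite basis, so the singular pairings analysed in \cite{ST} do not arise. We only need deterministic bounds on three derivatives of the Hamiltonian. These require pointwise control of the solutions, which we obtain from Gaussian concentration and the freedom to translate each dyadic block of the data separately.

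Several ingredients come from earlier work. The truncation and the inequality \eqref{psi} are adapted from \cite{ST}, and the use of Liouville's theorem follows \cite{Tz}. The role of the Gaussian divergence goes back to Cruzeiro \cite{Cr}. Conditioning on low frequencies is an idea of Bringmann \cite{Br} and of Deng, Nahmod and Yue \cite{DNY}. Singularity was proved through the evolution of high frequency observables by Coe and Tolomeo \cite{CT}, for the Szeg\H o equation. Almost sure local existence below $H^1$ is not new: see Nahmod and Staffilani \cite{NS}, and \cite{DNY} for much rougher data. What we need from (i) is the pointwise bound on the whole interval of existence.

\subsection{Applications}
The applications in \cite[Section 1.3]{ST} use only quasi-invariance, so they now hold for $s>\frac52$. Here is one of them, together with a precise form of the propagation of Fourier decay.

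\begin{cor}
Let $s>\frac52$ and $(t,x)\in\R\times\T^3$. Then the law of $u(t,x)$ has a density on $\C$, and almost surely
$\limsup_{|k|\to\infty}|k|^s|\widehat u_k(t)|/\sqrt{\log|k|}=\sqrt3$.
\end{cor}

Indeed, both statements hold at $t=0$, the second by the Borel--Cantelli lemmas.

Section \ref{sec:key} introduces the approximated system and states the two key estimates. Section \ref{sec:qi} deduces quasi-invariance from them. Section \ref{sec:prelim} collects our tools, and Section \ref{sec:div} proves the divergence estimate. Section \ref{sec:sing} proves the singularity. The approximation theory, including Theorem \ref{thm2}(i), is in the appendix.

\section{The approximated system and the key estimates}\label{sec:key}

\subsection{An approximated system}
We write $\mu=\mu_s$ and $e_k=e^{ik\cdot x}$, and we normalize the measure of $\T^3$. Fix a smooth radial function $\chi$, equal to $1$ for $|\xi|\le\frac12$ and to $0$ for $|\xi|\geq1$. For dyadic $N$, put $S_N=\chi(D/N)$ and $P_N=S_N-S_{N/2}$. Let $\Pi_M$ be the sharp projection on $|k|\leq M$, and let $\tau_af=f(\cdot+a)$. Complex conjugation preserves $\mu$ and reverses time, so we work on a fixed interval $[0,T]$ with $T>0$.

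We shall vary the data and the equation holomorphically. Identify $\C$ with $\R^2$. Multiplication by $i$ becomes a matrix $J$, and $F(u)=|u|^4u$ becomes the polynomial $(u_1^2+u_2^2)^2u$. We now allow $u$ to take values in $\C^2$, and we call $\R^2$-valued functions \emph{real}. Norms are Hermitian. Gradients $\nabla$ and transposes $\top$ refer to the bilinear pairing $\langle f,g\rangle=\int(f_1g_1+f_2g_2)$. In an eigenbasis of $J$, the group $e^{tJ\Delta}$ is $\operatorname{diag}(e^{it\Delta},e^{-it\Delta})$.

For dyadic $n$, let
\[
\cH_n(u)=\frac16\int(S_nu\cdot S_nu)^3,\qquad F_n=\nabla\cH_n=S_nF(S_n\,\cdot),\qquad F_{n,\theta}=(1-\theta)F_n+\theta F_{2n}.
\]
Let $\Phi_{n,\theta}(t)$ be the flow of $\partial_tu=J(\Delta u-F_{n,\theta}(u))$. It is the product of a flow on $\cE_n=\Pi_{2n}L^2$ and the linear flow on $\cE_n^\perp$. For real $\theta$ and real data, the flow on $\cE_n$ is Hamiltonian and conserves the mass. Hence it is global and preserves Lebesgue measure. Note that $\Phi_{n,1}=\Phi_{2n,0}$.

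To compare two truncations we go forward with one and backward with the other. Let $\theta\in[0,1]$, and let $\theta'\in\C$ with $|\theta'|\leq3$. The \emph{trajectory} of $f\in\cE_n$ is the solution, as long as it exists, of
\begin{equation}\label{traj}
\partial_tu=\varepsilon(t)J\big(\Delta u-F_{n,\theta(t)}(u)\big),\quad u(0)=f,\qquad
(\varepsilon(t),\theta(t))=\begin{cases}(1,\theta'),&0\le t\leq T,\\(-1,\theta),&T<t\leq2T.\end{cases}
\end{equation}
Its endpoint
\[
\Psi_{\theta,\theta'}(f)=u(2T)=\Phi_{n,\theta}(-T)\Phi_{n,\theta'}(T)f
\]
is holomorphic in $(f,\theta')$ on the open set where it is defined.

If $u$ solves \eqref{traj} and $v$ solves it up to an error $\mathrm e$, Gronwall's inequality gives
\begin{equation}\label{gron}
\|u(t)-v(t)\|_{2}\leq \exp\Big(C\int_0^t\big(\|u\|_\infty^4+\|v\|_\infty^4\big)\Big)\big(\|u(0)-v(0)\|_2+\|\mathrm e\|_{L^1([0,t];L^2)}\big).
\end{equation}
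For $v$ in a bounded subset of $C^\sigma$, $\sigma>0$, we also have
\begin{equation}\label{consist}
\|F_{n,\theta'}(v)-F(v)\|_\infty\lesssim n^{-\sigma}.
\end{equation}

\subsection{Approximation theory}
Fix $0<\sigma<s-\frac32$ and $R>0$, and let
\[
G=\Big\{u_0\in D_T:\ \sup_{0\le t\leq T}\|\Phi(t)u_0\|_{C^\sigma}\leq R\Big\}.
\]
This set is closed in $L^2$, and distances to it are measured in $L^2$. By Theorem \ref{thm2}(i), countably many such sets cover $D_T$ up to a null set.

From now on $n$ is large, and constants may depend on all the fixed parameters. A quantity is \emph{negligible} if it is $O(n^{-p})$ for every $p$. We write $a\lessapprox b$ if $a\leq C_\eta n^\eta b$ for every $\eta>0$. Given $\beta\in(0,1)$, put
\[
M=n^\beta,\qquad \phi=\Pi_Mu_0,\qquad Y=(\Pi_{2n}-\Pi_M)u_0,\qquad \rho=M^\kappa,\qquad \kappa=\tfrac12\big(s-\tfrac32-\sigma\big).
\]
For a constant $R_1$, let $\cO_\phi$ be the set of values of $Y$ with the following two properties:
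\begin{itemize}
\item $\rho\|Y\|_2\leq M^{-\sigma}$;
\item for all $\zeta\in\C$ with $|\zeta|\leq\rho$, all $a\in\T^3$ and all $\theta,\theta'$, the trajectory of $\phi+\zeta\tau_aY$ exists on $[0,2T]$ and is bounded by $R_1$ in $C^\sigma$.
\end{itemize}
The set $\cO_\phi$ is invariant under translations.

\begin{prop}[Approximation]\label{prop:approx}
For a suitable $R_1$ independent of $n$, the event
\[
\{\dist(\phi,G)\leq M^{-\sigma/2},\ Y\notin\cO_\phi\}
\]
has negligible probability $\epsilon_n$.
\end{prop}

We call $\phi$ \emph{admissible} if $Y\notin\cO_\phi$ has conditional probability at most $\sqrt{\epsilon_n}$ given $\phi$. For $v\in G$ we have $\|v-\Pi_Mv\|_2\lesssim M^{-\sigma}$. By Markov's inequality, outside an event of negligible probability,
\begin{equation}\label{adm}
\dist(u_0,G)\leq n^{-\sigma/2}\quad\Longrightarrow\quad\phi\text{ is admissible and }Y\in\cO_\phi.
\end{equation}
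If $u_0\in G$ and $Y\in\cO_\phi$, then \eqref{gron} and \eqref{consist} give
\begin{equation}\label{conv}
\sup_{0\le t\leq T}\|\Phi_{n,0}(t)u_0-\Phi(t)u_0\|_2\lesssim n^{-\sigma}.
\end{equation}

\subsection{The divergence estimate}
The marginal of $\mu$ on the real part of $\cE_n$ has density proportional to $e^{-E}$, where $E(f)=\langle w(D)f,f\rangle$. Define
\[
X(f)=\partial_{\theta'}\Psi_{\theta,\theta'}(f)\big|_{\theta'=\theta},\qquad Z(f)=DE(f)[X(f)].
\]
Up to sign, $Z$ is the divergence of $X$ with respect to $\mu$.

\begin{prop}[Divergence estimate]\label{prop:div}
Let $s>2$ and $\max(\frac12,s-\frac74)<\sigma<s-\frac32$. There is $\delta\in(0,1)$ with the following property. For each $\theta\in[0,1]$, outside an event whose probability is negligible uniformly in $\theta$, the condition $\dist(u_0,G)\leq n^{-\sigma/2}$ implies
\[
\|X(\Pi_{2n}u_0)\|_2\lesssim n^{-\sigma},\qquad|Z(\Pi_{2n}u_0)|\leq n^{-\delta}.
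\]
\end{prop}

\section{Proof of the quasi-invariance assuming the key estimates}\label{sec:qi}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
Take $\sigma$ as in Proposition \ref{prop:div}. Fix an open set $B\subset L^2$ and put
\[
m_{n,\theta}(r)=\mu\{u_0:\ \dist(u_0,G)\leq r,\ \Phi_{n,\theta}(T)u_0\in B\}.
\]
Let $h=n^{-p_0}$, where $p_0\geq2s+1$ is an integer. For $0\le\theta\leq1-h$, let $\Psi$ be the map $\Psi_{\theta,\theta+h}$, extended by the identity on $\cE_n^\perp$. We extend $E$ by $E(u)=E(\Pi_{2n}u)$.

Suppose that $\dist(u_0,G)\leq n^{-\sigma/2}$ and that $u_0$ avoids the exceptional events of \eqref{adm} and Proposition \ref{prop:div}. Then $\Psi_{\theta,\theta'}(\Pi_{2n}u_0)$ is holomorphic and bounded in $L^2$ for $|\theta'-\theta|\leq1$. Cauchy's estimates give
\[
\|\Psi u_0-u_0\|_2\leq Chn^{-\sigma},\qquad
|E(\Psi u_0)-E(u_0)|\leq hn^{-\delta}+Ch^2n^{2s}\leq2hn^{-\delta}.
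\]
By Liouville's theorem, $\mu(\Psi(A))=\int_Ae^{E-E\circ\Psi}d\mu$ for every Borel set $A$. Moreover $\Phi_{n,\theta}(T)\Psi=\Phi_{n,\theta+h}(T)$. Hence, for $r\leq n^{-\sigma/2}$ and every $p$,
\[
m_{n,\theta+h}(r)\leq e^{2hn^{-\delta}}m_{n,\theta}(r+Chn^{-\sigma})+C_pn^{-p}.
\]

Choose $r_n=C'n^{-\sigma}$ so that $r_{2n}+Cn^{-\sigma}\leq r_n$. Applying the last inequality $1/h$ times, we get
\[
m_{2n,0}(r_{2n})\leq e^{2n^{-\delta}}m_{n,0}(r_n)+C_pn^{-p}.
\]
Iterating over dyadic scales, we obtain, for large $n$ and all $n'>n$,
\[
m_{n',0}(r_{n'})\leq2m_{n,0}(r_n)+C_pn^{-p}.
\]

By \eqref{adm}, \eqref{conv} and the Borel--Cantelli lemma, $\Phi_{n',0}(T)u_0\to\Phi(T)u_0$ for almost every $u_0\in G$. Since $B$ is open, Fatou's lemma gives
\[
\mu(G\cap\Phi(T)^{-1}B)\leq\liminf_{n'\to\infty}m_{n',0}(r_{n'}).
\]
On the other hand, conservation of mass gives $E(\Phi_{n,0}(T)u_0)\leq Cn^{2s}$ when $\dist(u_0,G)\le1$. By Liouville's theorem again, $m_{n,0}(r_n)\leq e^{Cn^{2s}}\mu(B)$. Therefore
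\[
\mu(G\cap\Phi(T)^{-1}B)\leq2e^{Cn^{2s}}\mu(B)+C_pn^{-p}.
\]
The constants do not depend on $B$, so by outer regularity this holds for all Borel sets. Optimizing in $n$, we find that for every $p$
\begin{equation}\label{modulus}
\mu(G\cap\Phi(T)^{-1}B)\leq C_p\Big(\log\frac2{\mu(B)}\Big)^{-p}.
\end{equation}

Letting $R\to\infty$ gives $\nu_T\ll\mu$, and by symmetry $\nu_{-T}\ll\mu$. The measure $\nu_T$ is carried by $D_{-T}$. Conversely, let $B\subset D_{-T}$ satisfy $\nu_T(B)=0$. Then $\Phi(-T)B$ is $\mu$-null, so $\mu(B)=\nu_{-T}(\Phi(-T)B)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Almost surely $u_0\in H^\sigma$ for some $\sigma>1$. By \cite{IP} and the propagation of regularity proved in \cite[Appendix A]{ST}, the solution is global and belongs to the space $X^\sigma(I)$ of those papers for every bounded interval $I$. For $p>4$, the Strichartz estimate \cite[Corollary 2.2]{IP} gives
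\[
\|P_Nu\|_{L^p(I\times\T^3)}\lesssim N^{\frac32-\frac5p-\sigma}\|u\|_{X^\sigma(I)}.
\]
By Bernstein's inequality, $\|P_Nu\|_{L^p(I;L^\infty)}\lesssim N^{\frac32-\frac2p-\sigma}$. This is summable in $N$ when $p$ is close to $4$. Hence $\mu(D_t)=1$ for all $t$, and Theorem \ref{thm2}(ii) applies.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

\subsection{Deterministic tools}
The first lemma says that a trajectory depends smoothly on translations of the low frequencies of its datum, however rough the remaining part is.

\begin{lem}\label{lem:transl}
Let $f\in\cE_n$, $M\geq1$, $\phi=\Pi_Mf$ and $Y=f-\phi$. Let $U(t,a,\cdot)$ be the trajectory of $\tau_a\phi+Y$. Suppose that these trajectories exist on $[0,t_0]$ for all $a\in\T^3$, and that $\int_0^{t_0}\sup_{a,x}|U|^4dt\leq\Lambda$. Then, for every integer $p\geq0$,
\[
\|U(t_0)\|_{H^p_aL^2_x}\leq C_{p,\Lambda}M^p\|f\|_2 .
\]
\end{lem}

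\begin{proof}
The bound holds at time $0$. The operators $e^{tJ\Delta}$ and $S_n$ act in $x$ and commute with $\partial_a$. Apply Moser's inequality $\|F(V)\|_{H^p_a}\lesssim\|V\|_{L^\infty_a}^4\|V\|_{H^p_a}$ for each fixed $x$, and integrate its square in $x$. This gives
\[
\|F_{n,\theta(t)}(U)\|_{H^p_aL^2_x}\lesssim\sup_{a,x}|U|^4\,\|U\|_{H^p_aL^2_x}.
\]
Gronwall's inequality concludes the proof.
\end{proof}

Next we recall a classical count, based on the divisor bound as in \cite{Bo}.

\begin{lem}\label{lem:count}
Fix signs $\iota_i\in\{\pm1\}$, $\ell\in\Z^3$, $\lambda\in\Z$ and $N\geq1$. Consider the triples with $|k_i|\leq2n$, $k_1+k_2+k_3=\ell$ and $\sum\iota_i|k_i|^2=\lambda$, in which two prescribed vectors have length at most $N$. Their number is $\lessapprox N^4$.
\end{lem}

\begin{proof}
Each $k_i$ lies in a fixed ball of radius $2N$. Suppose first that the signs are not all equal, say $(+,+,-)$. Then $2(k_1-\ell)\cdot(k_2-\ell)=|\ell|^2-\lambda$. There are $O(N^3)$ choices for which all three terms of this scalar product vanish. Otherwise, fix the four coordinates outside a nonzero term. The divisor bound leaves $\lessapprox1$ choices for the last two.

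If the signs are equal, fix the second and third coordinates of all the $k_i$, in $O(N^4)$ ways. For the first coordinates $x,y,z$, the value of $p^2+pq+q^2$ is then prescribed, where $p=x-y$ and $q=y-z$. This again leaves $\lessapprox1$ choices.
\end{proof}

We also use the Strichartz estimate of Bourgain and Demeter \cite{BD}. For a bounded interval $I$, it reads
\begin{equation}\label{BD}
\|e^{it\Delta}\Pi_{2n}f\|_{L^{10/3}(I\times\T^3)}\lessapprox\|f\|_2.
\end{equation}

Let $u$ be a trajectory bounded by $R_1$ in $C^\sigma$. Let $L(t,t')$ be the propagator on $\cE_n$ of the equation \eqref{traj} linearized at $u$. For $t_1\in\{T,2T\}$, consider the second derivative of $u(t_1)$ with respect to the datum:
\begin{equation}\label{D2}
\begin{split}
\cT(a_1,a_2,a_3)&:=\langle D^2u(t_1)(a_1,a_2),a_3\rangle\\
&=-\int_0^{t_1}\varepsilon(t)\big\langle JD^2F_{n,\theta(t)}(u)(\cL_1a_1,\cL_2a_2),\cL_3a_3\big\rangle\,dt.
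\end{split}
\end{equation}
Here $\cL_1(t)=\cL_2(t)=L(t,0)$ and $\cL_3(t)=L(t_1,t)^\top$. We write $\|\cT\|_{HS(N)}$ for the Hilbert--Schmidt norm of the restriction of a trilinear form to $(\Pi_NL^2)^3$.

\begin{lem}\label{lem:der}
Under these assumptions the following hold.
\begin{enumerate}
\item[(a)] $L(t,t')$ and $L(t,t')^\top$ are uniformly bounded on $H^\gamma$ for $0\le\gamma<\sigma$.
\item[(b)] $\|\cL_ia\|_{L^{10/3}_{t,x}}\lessapprox\|a\|_2$ and $|\cT(a_1,a_2,a_3)|\lessapprox\prod\|a_i\|_2$.
\item[(c)] If $\sigma>\frac12$, then $\|\cT\|_{HS(N)}\lessapprox N^2$ for $1\le N\leq2n$.
\end{enumerate}
\end{lem}

\begin{proof}
The linearized equation and its transpose are free equations perturbed by terms $S_{n'}VS_{n'}$, with $n'\in\{n,2n\}$. The matrix functions $V$ are bounded in $C^\sigma$, so they are multipliers of $H^\gamma$. This proves (a).

Let $\mathsf e(t)=\exp(J\Delta\int_0^t\varepsilon)$. For a family $\cL(t)$ of operators on $\cE_n$, put
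\[
[\cL]=\|\cL(0)\|+\int_0^{t_1}\|\partial_t(\mathsf e(t)^{-1}\cL(t))\|\,dt,
\]
with operator norms on $L^2$. Then $[\cL_i]\lesssim1$. Any such $\cL$ is a superposition of free evolutions $\mathbf 1_{t\geq t'}\mathsf e(t)B$, in which the norms $\|B\|$ have total mass $[\cL]$. The form \eqref{D2} is a finite sum of space-time integrals of a bounded function $W$ times components of the three functions $S_{n'}\cL_ia_i$. By \eqref{BD} and H\"older's inequality, for arbitrary families $\cL_i$,
\begin{equation}\label{opb}
|\cT(a_1,a_2,a_3)|\lessapprox\prod_i[\cL_i]\,\|a_i\|_2.
\end{equation}
This proves (b).

Suppose now that two of the families take values in $\Pi_{N'}L^2$. We claim that
\begin{equation}\label{hsb}
\|\cT\|_{HS}\lessapprox N'^2\prod_i[\cL_i].
\end{equation}
Composing one argument with an operator $B$ multiplies the Hilbert--Schmidt norm by at most $\|B\|$. By superposition, it therefore suffices to treat free waves $e^{\pm it\Delta}$ on a time interval $I$ of length at most $2\pi$, with two inputs restricted to $\Pi_{N'}L^2$. The entries of the form are then the space-time Fourier coefficients of $\mathbf 1_IW$ at the points $-(\sum\iota_i|k_i|^2,\sum k_i)$. Lemma \ref{lem:count} and Bessel's inequality give \eqref{hsb}.

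To prove (c), we split $\cL_i\Pi_N=\cL_i'+\cL_i''$. In the equation for $\cL_i$, replace each $V$ by $S_{N_0}V$, where $N_0$ is the largest dyadic number not exceeding $N$. This changes $\cL_i$ by $O(N^{-\sigma})$ in the norm $[\,\cdot\,]$. Then truncate the Dyson series after $\lceil\log n\rceil$ terms. The error is negligible, because the terms decay factorially. Let $\cL_i'$ be the resulting operator composed with $\Pi_N$. It takes values in frequencies $O(N\log n)$, and
\[
[\cL_i']\lesssim1,\qquad[\cL_i'']\lesssim N^{-\sigma}.
\]

Expand $\cT$ accordingly. The terms with at least two factors $\cL_i'$ are $\lessapprox N^2$ by \eqref{hsb}. The other terms have at least two factors $\cL_i''$. On a space of dimension $O(N^3)$, the Hilbert--Schmidt norm of a trilinear form is at most $CN^3$ times its norm. So by \eqref{opb} these terms are $\lessapprox N^{3-2\sigma}\leq N^2$.
\end{proof}

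\subsection{Probabilistic tools}
We use the Gaussian Poincar\'e and concentration inequalities. We also use the Wiener chaos estimate $\|Q\|_{L^p}\leq C_{p,d}\|Q\|_{L^2}$ for Hilbert-valued Gaussian polynomials of degree $d$. See \cite{Bog} for these facts.

\begin{lem}\label{lem:poly}
Fix an admissible $\phi$. Let $Q$ take values in a finite dimensional Hilbert space. Suppose that $Q$ is holomorphic near the points $\phi+\zeta Y$ with $Y\in\cO_\phi$ and $|\zeta|\leq\rho$, and bounded by $\Lambda$ at these points. Let $Q^{[d]}(Y)$ be its Taylor polynomial of degree $d$ at $\phi$. Then
\[
\|Q(\phi+Y)-Q^{[d]}(Y)\|\leq\Lambda\rho^{-d}\quad\text{on }\cO_\phi,\qquad
\|Q^{[d]}\|_{L^p_Y}\leq C_{p,d}\Lambda\quad(p<\infty).
\]
\end{lem}

\begin{proof}
The first bound is Cauchy's estimate in $\zeta$. It gives $\|Q^{[d]}\|\leq2\Lambda$ on $\cO_\phi$, and so
\[
\|Q^{[d]}\|_{L^2}\leq2\Lambda+\epsilon_n^{1/8}\|Q^{[d]}\|_{L^4}.
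\]
By the Wiener chaos estimate, the last term can be absorbed on the left. The same estimate then gives the bound in $L^p$.
\end{proof}

Let $\sD$ denote the derivative with respect to the underlying real Gaussian variables.

\begin{lem}\label{lem:cum}
Let $F_1,F_2,F_3$ be centred Gaussian polynomials. Then, with the operator norm on $\sD^2F_i$,
\[
|\E F_1F_2F_3|\lesssim\sum_{\{i,j,k\}=\{1,2,3\}}\|\sD^2F_i\|_{L^3}\|\sD F_j\|_{L^3}\|\sD F_k\|_{L^3}.
\]
\end{lem}

\begin{proof}
Let $\mathcal QH(g)=\int_0^1\E'H(rg+\sqrt{1-r^2}\,g')\,dr$, where $g'$ is an independent copy of $g$. For centred $F$, we have the classical identity $\E FH=\E[\mathcal Q\sD F\cdot\sD H]$. Thus
\[
\E F_1F_2F_3=\E[(\mathcal Q\sD F_1\cdot\sD F_2)F_3]+\E[(\mathcal Q\sD F_1\cdot\sD F_3)F_2].
\]
Apply the identity again, to $F_3$ in the first term and to $F_2$ in the second. We conclude by H\"older's inequality, since $\|\mathcal QH\|_{L^3}\leq\|H\|_{L^3}$ and $\|\sD\mathcal QH\|_{L^3}\leq\|\sD H\|_{L^3}$.
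\end{proof}

\section{Proof of the divergence estimate}\label{sec:div}
In this section we prove Proposition \ref{prop:div}. Put
\[
\gamma=s-\tfrac74\in(0,\sigma),\qquad M_1=n^{\sigma/(4s)},\qquad M=M_1^{1/16}.
\]
By \eqref{adm}, we may fix an admissible $\phi$. Expectations are taken in $Y$.

\medskip\noindent\textbf{Step 1: the Hamiltonian of $X$.}
Let $\cH'=\cH_{2n}-\cH_n$ and
\[
A(f)=\int_0^T\cH'(\Phi_{n,\theta}(t)f)\,dt.
\]
Differentiating the equation in $\theta$ gives $X=-\int_0^TL(t,0)^{-1}J\nabla\cH'(u(t))\,dt$. The propagator is symplectic, that is, $L^{-1}J=JL^\top$. Hence
\begin{equation}\label{XA}
X=-J\nabla A,\qquad Z(f)=2DA(f)[Jw(D)f].
\end{equation}

We claim that at all points $f=\phi+\zeta Y$ with $Y\in\cO_\phi$ and $|\zeta|\leq\rho$,
\begin{equation}\label{Abounds}
\|\nabla A\|_2\lesssim n^{-\sigma},\qquad\|\nabla A\|_{H^\gamma}+\|\nabla^2A\|_{H^\gamma\to H^\gamma}\lesssim1,\qquad\|D^3A\|_{HS(N)}\lessapprox N^2.
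\end{equation}
The bounds on $\nabla A=\int_0^TL(t,0)^\top\nabla\cH'(u(t))\,dt$ follow from \eqref{consist} and Lemma \ref{lem:der}(a). For the others, note that $\nabla A=J\partial_{\theta'}\Psi_{\theta,\theta'}|_{\theta'=\theta}$. Lemma \ref{lem:der} bounds $D\Psi_{\theta,\theta'}$ and $D^2\Psi_{\theta,\theta'}$ for $|\theta'-\theta|\leq1$, and Cauchy's estimate in $\theta'$ gives the claim. In particular, $\|X\|_2\lesssim n^{-\sigma}$.

\medskip\noindent\textbf{Step 2: the derivative of $A$ along the free flow.}
By the group property,
\[
DA(f)[J\Delta f-JF_{n,\theta}(f)]=\cH'(\Phi_{n,\theta}(T)f)-\cH'(f).
\]
Therefore the function $B(f):=DA(f)[J\Delta(f-\phi)]$ satisfies
\[
B(f)=\cH'(\Phi_{n,\theta}(T)f)-\cH'(f)+DA(f)[JF_{n,\theta}(f)-J\Delta\phi].
\]
Take the gradient with $\phi$ fixed:
\begin{align*}
\nabla B={}&L(T,0)^\top\nabla\cH'(u(T))-\nabla\cH'(f)\\
&+\nabla^2A\,[JF_{n,\theta}(f)-J\Delta\phi]-DF_{n,\theta}(f)J\nabla A.
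\end{align*}
Since $\|\Delta\phi\|_{H^\gamma}\lesssim M^2$, Lemma \ref{lem:der}(a) and \eqref{Abounds} give, at the same points,
\begin{equation}\label{Bbound}
\|\nabla B\|_{H^\gamma}\lesssim M^2.
\end{equation}

\medskip\noindent\textbf{Step 3: reduction to a polynomial.}
Split $w=w_0+w_1$, where $w_0(k)=\chi(k/M_1)w(k)$. By \eqref{Abounds}, the contribution of $w_0$ to $Z$ in \eqref{XA} is $O(n^{-\sigma}M_1^{2s})=O(n^{-\sigma/2})$.

The contribution of $w_1$ is holomorphic and $O(n^{2s})$ at the points of Step 1. Fix $d\geq3$ such that $\rho^{d}\geq n^{2s+1}$, and put
\[
\mathbf A=A^{[d]},\qquad\mathbf Z=D\mathbf A(Y)[Jw_1(D)Y],\qquad\mathbf B=D\mathbf A(Y)[J\Delta Y].
\]
Differentiation along a linear vector field preserves the degree of homogeneity in $Y$, and $w_1(D)\phi=0$. So $\mathbf B=B^{[d]}$, and by Lemma \ref{lem:poly} the contribution of $w_1$ equals $2\mathbf Z+O(n^{-1})$ on $\cO_\phi$. Derivatives of Taylor polynomials are Taylor polynomials of derivatives. Lemma \ref{lem:poly}, \eqref{Abounds} and \eqref{Bbound} therefore give
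\begin{equation}\label{moments}
\E\|\nabla\mathbf B\|_{H^\gamma}^2\lesssim M^4,\qquad\E\|D^3\mathbf A\|_{HS(N)}^2\lessapprox N^4.
\end{equation}

\medskip\noindent\textbf{Step 4: the Hermite expansion.}
Write $\mathbf A=\sum_\nu a_\nu h_\nu$. Here $\nu$ runs over the multisets $\{(k_1,\iota_1),\dots,(k_r,\iota_r)\}$ with $r\leq d$, $M<|k_i|\leq2n$ and $\iota_i=\pm1$. The $h_\nu$ are the normalized Wick products of the $g_{k_i}^{\iota_i}$, where $g^+=g$ and $g^-=\bar g$. They are orthonormal.

For a real radial symbol $b$, the flow $e^{tJb(D)}$ sends $g_k$ to $e^{itb(k)}g_k$. It thus multiplies $h_\nu$ by $\exp(it\sum\iota_ib(k_i))$. Consequently
\[
\mathbf Z=i\sum_\nu\psi_\nu a_\nu h_\nu,\qquad\mathbf B=-i\sum_\nu\Omega_\nu a_\nu h_\nu,
\]
where $\psi_\nu=\sum\iota_iw_1(k_i)$ and $\Omega_\nu=\sum\iota_i|k_i|^2$.

Order the frequencies so that $|k_1|\geq|k_2|\geq\cdots$, and set $k_i=0$ for $i>r$. We have $\psi_\nu=0$ unless $|k_1|\geq M_1/2$. Moreover,
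\begin{equation}\label{psi}
|\psi_\nu|\lesssim|k_1|^{2s-2}\big(|\Omega_\nu|+|k_3|^2\,\mathbf 1_{|k_2|\geq|k_1|/(2d)}\big).
\end{equation}
Indeed, $|\psi_\nu|\lesssim|k_1|^{2s}$ always. If $|k_2|<|k_1|/(2d)$, then $|\Omega_\nu|\geq|k_1|^2/2$. If $\iota_1=\iota_2$, then $|k_1|^2\leq|\Omega_\nu|+d|k_3|^2$. In the remaining case, the mean value theorem in the variable $|k|^2$ gives
\[
|w_1(k_1)-w_1(k_2)|\lesssim|k_1|^{2s-2}\big(|\Omega_\nu|+d|k_3|^2\big),
\]
and the other terms of $\psi_\nu$ are $O(|k_3|^{2s})$. This proves \eqref{psi}.

The derivative $\partial_{g_k^\iota}$ removes one copy of $(k,\iota)$ from $h_\nu$ and multiplies by the square root of its multiplicity. It is also $w(k)^{-1/2}$ times the corresponding derivative in the Fourier coefficient of $Y$. By \eqref{moments}, the first term of \eqref{psi} contributes to $\E|\mathbf Z|^2$ at most a constant times
\[
\sum_{|k|\geq M_1/2}\sum_{\iota}|k|^{4s-4}\,\E|\partial_{g_k^\iota}\mathbf B|^2
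\lesssim M_1^{2s-4-2\gamma}\,\E\|\nabla\mathbf B\|_{H^\gamma}^2\lesssim M_1^{-1/4}.
\]

The second term of \eqref{psi} occurs only if $r\geq3$. For $N/2<|k_1|\leq N$, its square is $O(N^{4s-4}|k_3|^4)$. Since $|k_2|\sim N$, $|k_3|>M$ and $s>2$, we have
\[
\frac{N^{4s-4}|k_3|^4}{w(k_1)w(k_2)w(k_3)}\lesssim N^{-4}M^{4-2s}.
\]
Differentiating in the three largest frequencies, we bound the contribution of this term by
\[
C\sum_{N\leq2n}N^{-4}M^{4-2s}\,\E\|D^3\mathbf A\|_{HS(N)}^2\lessapprox M^{4-2s}.
\]

Thus $\E|\mathbf Z|^2\lesssim n^{-6\delta}$ for some $\delta\in(0,\frac14)$. By the Wiener chaos estimate, $|\mathbf Z|\leq n^{-2\delta}$ outside an event of negligible probability. Together with Step 3, this proves Proposition \ref{prop:div}.\qed

\section{Singularity below the threshold}\label{sec:sing}
Let $\frac32<s\leq2$, so that $\sigma<\frac12$. We return to the complex notation of \eqref{NLS}; linearized operators are then real-linear. For large dyadic $N$, we take
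\[
c_0=\sigma^2/16,\qquad M=N^{1-c_0/20},\qquad n=N^{q_0},
\]
where $q_0$ is an integer with $q_0\sigma\geq100$. The symbol $\lessapprox$ now hides arbitrarily small powers of $N$.

\subsection{A cubic observable}
Fix $j\in\Z$ and a large absolute constant $C_0$. Define
\[
\Lambda_N=\big\{k\in\Z^3:\ N\leq|k|\leq C_0N,\ \ |k\cdot\ell|\geq N^{1/2}\text{ whenever }\ell\in\Z^3,\ 0<|\ell|\leq N^{\sigma/16}\big\}.
\]
Let $\gcd(k)$ be the greatest common divisor of the coordinates of $k$, and put
\[
\Gamma_N=\big\{(k,l,m)\in\Lambda_N^3:\ m=k+l,\ \ k\cdot l=j,\ \ \gcd(k),\gcd(l)\leq\log N\big\}.
\]

\begin{lem}\label{lem:Gamma}
We have $\#\Gamma_N\gtrsim N^4$, and each vector occurs in $\lessapprox N$ triples of $\Gamma_N$.
\end{lem}

\begin{proof}
Let $|k|\sim N$ and $\gcd(k)=d$. The lattice $k^\perp\cap\Z^3$ has covolume $|k|/d$. It contains the vector products of $k/d$ with the coordinate vectors, so it has a fundamental domain of diameter $O(N)$. Hence a disc of radius $CN$, with $C$ large, contains $\sim dN$ points of any translate of this lattice. This counts the triples with given $k$ or given $l$. If $m$ is given, then $|2k-m|^2=|m|^2-4j$. This has $\lessapprox N$ solutions, by the divisor bound for sums of two squares.

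For the lower bound, take $k$ primitive with $N\leq|k|\leq2N$. Then take $l$ with $k\cdot l=j$ and $4N\leq|l|\leq(C_0-2)N$. This gives $\gtrsim N^4$ triples. Those with $\gcd(l)>\log N$ number
\[
O\Big(\sum_{d>\log N}(N/d)^3\,dN\Big)=o(N^4).
\]
Finally, only $O(N^{5/2+3\sigma/16})$ vectors violate the second condition in the definition of $\Lambda_N$. Each of them occurs in $\lessapprox N$ of the remaining triples, so we discard $o(N^4)$ more.
\end{proof}

With $C_k=1/w(k)$, define
\[
I_N(f^1,f^2,f^3)=\sum_{\Gamma_N}\widehat f^1_k\,\widehat f^2_l\,\overline{\widehat f^3_m},\qquad
c_N=\sum_{\Gamma_N}(C_lC_m+C_kC_m-C_kC_l),
\]
and write $I_N(f)=I_N(f,f,f)$. Each summand of $c_N$ equals $C_kC_lC_m\big(w(k)+w(l)-w(m)\big)$. Since $|m|^2=|k|^2+|l|^2+2j$ and $s>1$, it is negative and of size $N^{-4s}$. The monomials $g_kg_l\bar g_m$ are orthogonal up to exchanging $k$ and $l$. Using $s\leq2$, we get
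\begin{equation}\label{cN}
|c_N|\sim N^{-4s}\#\Gamma_N\gtrsim N^{2-3s},\qquad\E\big|I_N(u_0)/c_N\big|^2\lesssim N^{2s-4}\leq1.
\end{equation}

For a bounded function $u$ on $[0,T]\times\T^3$, put
\[
\Theta(t)=3\int_0^t\!\!\int|u|^4,\qquad q(t)=\int|u|^2u\,dx,\qquad
\Xi_j=-6i\int_0^Te^{2ij(T-t)-i(\Theta(T)-\Theta(t))}q(t)\,dt.
\]

\begin{prop}\label{prop:signal}
For almost every $u_0\in G$, with $\Theta$ and $\Xi_j$ computed from $u(t)=\Phi(t)u_0$,
\[
\frac{I_N(\Phi(T)u_0)}{c_N}-e^{2ijT-i\Theta(T)}\,\frac{I_N(u_0)}{c_N}\longrightarrow\Xi_j\qquad\text{as }N\to\infty\text{ dyadically}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm2}(iii)]
The variables $I_N(u_0)/c_N$, $N=2^p$, are centred and have bounded variances. They are independent at scales separated by a factor larger than $C_0$. By the strong law of large numbers, their Ces\`aro means in $p$ tend to $0$ almost surely. Let $\mathcal Z$ be the set of functions for which these means tend to $0$ for every $j\in\Z$. Then $\mu(\mathcal Z)=1$.

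By Proposition \ref{prop:signal}, for almost every $u_0\in G$ the same means evaluated at $\Phi(T)u_0$ tend to $\Xi_j$. Suppose that $\Xi_j=0$ for all $j$. Then the $\pi$-periodization of $\mathbf 1_{[0,T]}e^{i\Theta}q$ vanishes almost everywhere. But $e^{i\Theta}q$ is continuous on $[0,T]$, and $T\notin\pi\Z$. So this periodization has a jump equal to $q(0)$ at $t=0$, and we must have $q(0)=0$. This is a null event, because $q(0)=\int|u_0|^2u_0$ is a nonzero polynomial in $(g_0,\bar g_0)$.

Hence $\Phi(T)u_0\notin\mathcal Z$ for almost every $u_0\in G$. Letting $R\to\infty$ gives $\nu_T(\mathcal Z)=0$.
\end{proof}

\subsection{Averaging for the linearized flow}
Fix an admissible $\phi$. For $Y\in\cO_\phi$, let $u(t)=\Phi_{n,0}(t)(\phi+Y)$, and let $L$ be the propagator linearized at $u$. Let $\Theta^0,q^0,\Xi^0_j$ be computed from $\Phi_{n,0}(t)\phi$, so that they do not depend on $Y$. By \eqref{gron} and \eqref{conv}, they differ by $O(M^{-\sigma})$ from the quantities computed from $S_nu$, or from $\Phi(t)u_0$ when $u_0\in G$. Let $\Pi$ be the projection on the frequencies in $\Lambda_N$, and put
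\[
L^0(t,t')=e^{-i(\Theta^0(t)-\Theta^0(t'))}e^{i(t-t')\Delta}.
\]

\begin{lem}\label{lem:avg}
For $Y\in\cO_\phi$ and $t,t'\in[0,T]$, the operators $(L-L^0)(t,t')\,\Pi$ and $\Pi\,(L-L^0)(t,t')$ have norm $O(N^{-c_0})$ on $L^2$.
\end{lem}

\begin{proof}
Both $L$ and $L^0$ satisfy $L(t,t')^\top=J^{-1}L(t',t)J$. So it suffices to treat the first operator. Let $f(\tau)=L^0(\tau,t')\Pi a$ with $\|a\|_2\leq1$. By Duhamel's formula,
\[
(L-L^0)(t,t')\Pi a=-\int_{t'}^tL(t,\tau)\,i\,h(\tau)\,d\tau,\qquad h=S_n(Vf+W\bar f)-\dot\Theta^0f,
\]
where $V=3|S_nu|^4$ and $W=2|S_nu|^2(S_nu)^2$.

Let $K=N^{\sigma/16}$. At the cost of $O(N^{-c_0})$, we may replace $V$ and $W$ by $\chi(D/K)V$ and $\chi(D/K)W$, and replace $\dot\Theta^0$ by $\widehat V(\tau,0)$. The zero mode of $V$ then cancels, and the outer $S_n$ acts as the identity. The operator $L(t,\tau)e^{i\tau\Delta}$ is Lipschitz in $\tau$. After an integration by parts, it is therefore enough to bound $\int_Ie^{-i\tau\Delta}h\,d\tau$ for intervals $I\subset[0,T]$.

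Each of the $O(K^3)$ remaining Fourier modes $\ell$ of $V$ or $W$ contributes a weighted shift of the Fourier coefficients of $\Pi a$ or of its conjugate. The weights are integrals $\int_Ie^{i\tau\Omega}b(\tau)\,d\tau$, where
\[
\Omega=2k\cdot\ell+|\ell|^2\quad(\ell\neq0)\qquad\text{or}\qquad\Omega=|\ell-k|^2+|k|^2.
\]
In both cases $|\Omega|\geq N^{1/2}$. The amplitude $b$ is a Fourier coefficient of $V$ or $W$ times a Lipschitz phase. It is bounded in $C^{\sigma/2}$, because Duhamel's formula and the $C^\sigma$ bound give $\|u(\tau)-u(\tau')\|_2\lesssim|\tau-\tau'|^{\sigma/2}$. So each weight is $O(N^{-\sigma/4})$. The total is $O(K^3N^{-\sigma/4})=O(N^{-c_0})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:signal}}
Expectations are again taken in $Y$. Let $\mathbf u(Y)$ be the Taylor polynomial of $\Phi_{n,0}(T)$ at $\phi$. By Lemmas \ref{lem:der} and \ref{lem:poly}, we can fix its degree so that $\mathbf u$ and its first two derivatives approximate those of $u(T)$ within $N^{-100}$ on $\cO_\phi$. They also have $L^p_Y$ norms $O(n^C)$. The complement of $\cO_\phi$ thus makes a negligible contribution to every expectation below, and we ignore it.

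\medskip\noindent\textbf{Step 1: centring.}
Let $\bar u=\E[\mathbf 1_{\cO_\phi}u(T)]$. The set $\cO_\phi$ and the law of $Y$ are invariant under translations. Hence $\tau_a\bar u=\E[\mathbf 1_{\cO_\phi}U(T,a,\cdot)]$, with $U$ as in Lemma \ref{lem:transl}. That lemma gives $\|\bar u\|_{H^p}\lesssim M^p$ for all $p$. So $\Pi\bar u$ is negligible, and $\|\E\,\Pi\mathbf u\|_2\lesssim N^{-100}$. Define the centred polynomials
\[
z=\Pi L^0(T,0)Y,\qquad r=\Pi\mathbf u-\E\,\Pi\mathbf u-z.
\]
We write $z_k,r_k$ for their Fourier coefficients. By Lemmas \ref{lem:avg} and \ref{lem:der}(b), the following operator norm bounds hold on $\cO_\phi$:
\begin{equation}\label{zr}
\|\sD z\|\lesssim N^{-s},\qquad\|\sD r\|\lesssim N^{-c_0}M^{-s}\leq N^{-s-c_0/2},\qquad\|\sD^2r_k\|\lesssim N^{-2s+c_0/4}.
\end{equation}
Also
\begin{equation}\label{Iz}
I_N(z)=e^{2ijT-i\Theta^0(T)}I_N(u_0).
\end{equation}
It remains to study the seven terms $I_N(f^1,f^2,f^3)$ with $f^i\in\{z,r\}$ that contain at least one $r$.

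\medskip\noindent\textbf{Step 2: variances.}
Let $\lambda_i$ be the bound for $\|\sD f^i\|$ in \eqref{zr}. By Poincar\'e's inequality, $\Var I_N(f^1,f^2,f^3)$ is bounded by a constant times
\[
\lambda_1^2\sum_k\E|H_k|^2,\qquad H_k=\sum_{(l,m):\,(k,l,m)\in\Gamma_N}f^2_l\overline{f^3_m},
\]
plus two analogous terms. Poincar\'e's inequality also gives $\E|f^i_l|^2\lesssim\lambda_i^2$. Applying it to $H_k$ and using Lemma \ref{lem:Gamma}, we get $\Var H_k\lessapprox N\lambda_2^2\lambda_3^2$.

The matrix $(\E f^2_l\overline{f^3_m})_{l,m}$ has size $O(N^3)$. By Poincar\'e's inequality once more, its operator norm is $O(\lambda_2\lambda_3)$. The pair $(l,m)$ determines $k$, so the Cauchy--Schwarz inequality gives
\[
\sum_k|\E H_k|^2\lessapprox N\sum_{l,m}|\E f^2_l\overline{f^3_m}|^2\lesssim N^4\lambda_2^2\lambda_3^2.
\]
Therefore $\Var I_N(f^1,f^2,f^3)\lessapprox N^4\lambda_1^2\lambda_2^2\lambda_3^2$. By \eqref{cN} and \eqref{zr}, each of the seven terms has standard deviation $\lessapprox N^{-c_0/2}|c_N|$.

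\medskip\noindent\textbf{Step 3: means.}
Suppose that at least two of the $f^i$ equal $r$. Since $\sD^2z=0$, Lemma \ref{lem:cum} and \eqref{zr} bound the mean of each summand by $CN^{-4s-c_0/4}$. These terms contribute $O(N^{-c_0/4}|c_N|)$.

For the terms with exactly one $r$, we integrate by parts twice. For example,
\[
\E[r_kz_l\bar z_m]=C_lC_m\,e^{iT(|m|^2-|l|^2)}\,\E\big[\bar\partial_l\partial_m\widehat{\mathbf u}_k\big],
\]
where $\partial_m$ and $\bar\partial_l$ are Wirtinger derivatives in the Fourier coefficients of the datum. The right side is computed from \eqref{D2}, with each $a_i$ a unit multiple of one of $e_k,e_l,e_m$.

In \eqref{D2}, replace each $\cL_ia_i$ by the plane wave obtained from $L^0$. The difference is $O(N^{-c_0})$ in $L^2_{t,x}$ by Lemma \ref{lem:avg}, and it is $\lessapprox1$ in $L^{10/3}_{t,x}$ by Lemma \ref{lem:der}(b). By interpolation it is $\lessapprox N^{-c_0/6}$ in $L^3_{t,x}$. Since $\partial_u\partial_{\bar u}F=6|u|^2u$ and $m=k+l$, we find
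\[
\bar\partial_l\partial_m\widehat{\mathbf u}_k=-6i\int_0^Te^{-i(T-t)|k|^2-i(\Theta^0(T)-\Theta^0(t))}\,e^{it(|l|^2-|m|^2)}q^0(t)\,dt+O(N^{-c_0/7}).
\]
As $|m|^2-|k|^2-|l|^2=2j$, this gives
\[
\E[r_kz_l\bar z_m]=C_lC_m\big(\Xi_j^0+O(N^{-c_0/7})\big).
\]
The same formula holds with $k$ and $l$ exchanged. Using $\partial_u^2F=6|u|^2\bar u$, we obtain in the same way
\begin{align*}
\E[z_kz_l\bar r_m]&=C_kC_l\,e^{-iT(|k|^2+|l|^2)-2i\Theta^0(T)}\,\overline{\E[\partial_k\partial_l\widehat{\mathbf u}_m]}\\
&=-C_kC_l\big(\Xi_j^0+O(N^{-c_0/7})\big).
\end{align*}
Summing over $\Gamma_N$, we conclude that
\[
\E[I_N(z+r)-I_N(z)]=c_N\big(\Xi_j^0+O(N^{-c_0/7})\big).
\]

\medskip\noindent\textbf{Step 4: conclusion.}
By Steps 2 and 3 and Chebyshev's inequality, there is $c>0$ such that
\[
\big|(I_N(z+r)-I_N(z))/c_N-\Xi_j^0\big|\leq N^{-c}
\]
with conditional probability $1-O(N^{-c})$. For $u_0\in G$ and $Y\in\cO_\phi$, Step 1 and \eqref{conv} give $\|\Pi\Phi(T)u_0-(z+r)\|_2\lesssim N^{-100}$. So we may replace $I_N(z+r)$ by $I_N(\Phi(T)u_0)$.

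Now use \eqref{Iz}, and replace $\Theta^0,\Xi_j^0$ by $\Theta,\Xi_j$. The error is $O\big(M^{-\sigma}(1+|I_N(u_0)/c_N|)\big)$. By \eqref{cN}, it is $O(M^{-\sigma/2})$ outside an event of probability $O(M^{-\sigma})$. Together with \eqref{adm}, all the exceptional probabilities are summable over dyadic $N$. The Borel--Cantelli lemma completes the proof.\qed

\appendix
\section{Long time approximations}

\subsection{Low frequencies control high frequencies}
The following statement uses no dispersive estimate. Its constants are uniform in $n$.

\begin{prop}\label{prop:low}
Let $s'>\frac32$, $0<\sigma<s'-\frac32$ and $R,T>0$. There is $c>0$ such that the following holds for all sufficiently large dyadic $K$. Fix $n,\theta,\theta'$ and a complex symbol $b$ with $|b(k)|\leq\langle k\rangle^{s-s'}$. With probability at least $1-e^{-K^c}$, the trajectory $u$ of $f=b(D)\Pi_{2n}u_0$ has this property: whenever it exists on $[0,t_0]$ and $\|S_Ku\|_{L^4([0,t_0];L^\infty)}\leq R$, we have
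\[
\|P_Nu(t)\|_\infty\leq N^{-\sigma}\qquad\text{for all }N>K,\ t\leq t_0.
\]
\end{prop}

\begin{proof}
Choose $\sigma_1\in(\sigma,s'-\frac32)$ and $\alpha\in(0,1)$ with $\alpha s'>\sigma_1+\frac32$. For dyadic $N$, let $N_*$ be the largest dyadic number not exceeding $N^\alpha$. Discarding an event of probability $O(e^{-cK^2})$, we assume that $\|f\|_{H^{\sigma_1}}\leq K$.

A sequence $\ba=(a_L)$ in $\T^3$, indexed by the dyadic numbers $L>K_*$, acts on functions by translating the block $L/2<|k|\leq L$ by $a_L$. Let $u^{\ba}$ be the trajectory of $\ba f$. Put
\[
\omega(t)=\sup_{\ba}\|u^{\ba}(t)\|_\infty,\qquad R'=R+(2T)^{1/4}+1.
\]
Let $t_*$ be the supremum of the times $t\le2T$ such that all the $u^{\ba}$ exist on $[0,t]$ and $\|\omega\|_{L^4([0,t])}\leq R'$.

\medskip\noindent\textbf{Step 1: concentration.}
We claim that, outside an event of the required probability,
\begin{equation}\label{conc}
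\|S_{2N}(u^{\ba}-u^{\bb})(t)\|_\infty\leq N^{-\sigma_1}
\end{equation}
for all $N\geq K$, all $t<t_*$, and all $\ba,\bb$ whose entries agree for $L\leq N_*$.

First fix $N,t,x,\ba,\bb$. Consider the data whose trajectory exists on $[0,t]$ with norm at most $R'$ in $L^4L^\infty$. By \eqref{gron} and Bernstein's inequality, the map sending such a datum to the value $S_{2N}u(t,x)$ is $CN^{3/2}$-Lipschitz in $L^2$. Extend each of its real components to all of $\cE_n$ with the same Lipschitz constant, and call the extension $h$.

Condition on the $g_k$ with $|k|\leq N_*$. Then $h(\ba f)$ and $h(\bb f)$ have the same law, because translations only rotate the phases of the remaining $g_k$. Both are $CN^{3/2}N_*^{-s'}$-Lipschitz functions of those variables. By Gaussian concentration around their common mean and the choice of $\alpha$, there is $c_1>0$ such that
\begin{equation}\label{conc2}
\mathbb P\big(|h(\ba f)-h(\bb f)|>\tfrac12N^{-\sigma_1}\big)\leq Ce^{-N^{c_1}}.
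\end{equation}
If $t<t_*$, then $h(\ba f)=S_{2N}u^{\ba}(t,x)$, and likewise for $\bb$.

We now discretize the parameters. For $t<t_*$ we have $\|u^{\ba}\|_2\lesssim K\leq N$ and
\[
\|\partial_tS_{2N}u^{\ba}\|_\infty\lesssim N^C(1+\omega^3),\qquad\|\nabla_xS_{2N}u^{\ba}\|_\infty\lesssim N^C.
\]
Changing all the $a_L$ with $L>N^{p}$ changes $\ba f$ by at most $CKN^{-p\sigma_1}$ in $L^2$. Take $p$ large, and then $p'$ much larger. Round $t$ down, and round $x$ and the $a_L$ with $L\leq N^p$, on grids of mesh $N^{-p'}$. Set the other $a_L$ equal to $0$. By the bounds above and \eqref{gron}, this changes $S_{2N}u^{\ba}(t,x)$ by at most $\frac14N^{-\sigma_1}$. Rounding preserves the agreement of $\ba$ and $\bb$. There are at most $e^{C\log^2N}$ rounded parameters. Summing \eqref{conc2} over them and over $N\geq K$ proves the claim.

\medskip\noindent\textbf{Step 2: high frequencies.}
Fix $N>K$, $t<t_*$ and $\ba$. Write $\ba f=\phi+Y$ with $\phi=\Pi_{N_*}\ba f$, and define $U$ as in Lemma \ref{lem:transl}. By translation invariance of the equation,
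\[
U(t,a,x)=u^{\bb}(t,x+a),
\]
where $\bb$ is obtained from $\ba$ by subtracting $a$ from every entry with $L>N_*$. In particular $|U|\leq\omega$, so Lemma \ref{lem:transl} applies.

Let $p_N$ be the kernel of $P_N$. It is even and bounded in $L^1$, and $P_N=P_NS_{2N}$. By \eqref{conc},
\begin{align*}
P_Nu^{\ba}(t,x)&=\int p_N(a)\,S_{2N}u^{\ba}(t,x+a)\,da\\
&=\int p_N(a)\,(S_{2N}U)(t,a,x)\,da+O(N^{-\sigma_1}),
\end{align*}
where $S_{2N}$ acts in $x$. By Bernstein's inequality and Lemma \ref{lem:transl}, the last integral is at most
\[
CN^{3/2}\|p_N\|_{H^{-p}}\|U(t)\|_{H^p_aL^2_x}\lesssim N^3(N_*/N)^pK.
\]
This is $O(N^{-\sigma_1})$ when $p$ is large. Hence, for large $K$,
\begin{equation}\label{high}
\|P_Nu^{\ba}(t)\|_\infty\leq N^{-\sigma}\qquad(N>K,\ t<t_*).
\end{equation}

\medskip\noindent\textbf{Step 3: continuation.}
When $N=K$, all pairs $\ba,\bb$ are allowed in \eqref{conc}. Taking $\bb=0$ and using \eqref{high}, we get
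\[
\omega(t)\leq\|S_Ku(t)\|_\infty+1\qquad(t<t_*).
\]
Suppose that $t_*<t_0$. Then $\|\omega\|_{L^4([0,t_*))}\leq R'-1$. By \eqref{gron} with $v=0$, the $u^{\ba}$ stay in a bounded subset of the finite dimensional space $\cE_n$. They all continue beyond $t_*$ with a common bound, which contradicts the definition of $t_*$. So $t_*\geq t_0$, and \eqref{high} with $\ba=0$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}(i)}
Fix $0<\sigma<s-\frac32$ and let $u^n(t)=\Phi_{n,0}(t)\Pi_{2n}u_0$. We apply Proposition \ref{prop:low} with $s'=s$, $b=1$ and $\theta=\theta'=0$. For fixed $K$, Fatou's lemma shows that, with probability at least $1-e^{-K^c}$, its conclusion holds for infinitely many $n$. We work on this event and along this subsequence.

For existence, take $R=T=1$ and assume $\|u_0\|_2\leq K$. Conservation of mass gives $\|S_Ku^n\|_\infty\leq CK^{5/2}$. So the hypothesis of the proposition holds up to the time $t_K=(CK^{5/2})^{-4}$, and $u^n$ is bounded in $L^\infty([0,t_K];C^\sigma)$. By \eqref{gron} and \eqref{consist}, the subsequence is Cauchy in $C([0,t_K];L^2)$, and its limit is a solution. Hence $\mu(D_{t_K})\to1$ as $K\to\infty$.

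For regularity, let $u$ be a solution on $[0,T]$ with $\|u\|_{L^4L^\infty}\leq R_0$. Let $C_1$ bound the norms of all the $S_K$ on $L^\infty$, and apply the proposition with $R=C_1R_0+1$. As long as $\|S_Ku^n\|_{L^4([0,t];L^\infty)}\leq R$, it gives $\|u^n\|_{L^4([0,t];L^\infty)}\leq R+T^{1/4}$. Then \eqref{gron} yields
\[
\|u^n-u\|_{L^\infty([0,t];L^2)}\lesssim\|u_0-\Pi_{2n}u_0\|_2+\|F_n(u)-F(u)\|_{L^1([0,T];L^2)}.
\]
The right side tends to $0$ by dominated convergence. For large $n$, Bernstein's inequality improves the bound on $S_Ku^n$ to $R-\frac12$. By continuity, all these bounds hold on $[0,T]$. Passing to the limit gives $\|P_Nu(t)\|_\infty\leq N^{-\sigma}$ for $N>K$, so $u$ is bounded in $C^\sigma$. Finally let $K\to\infty$, then $R_0\to\infty$, and let $\sigma\uparrow s-\frac32$ along a sequence.\qed

\subsection{Proof of Proposition \ref{prop:approx}}
Since $\rho^2\,\E\|Y\|_2^2\lesssim M^{-2\sigma-2\kappa}$, the bound $\rho\|Y\|_2\leq M^{-\sigma}$ fails with negligible probability. The datum $\phi+\zeta\tau_aY$ corresponds to the symbol
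\[
b(k)=\mathbf 1_{|k|\leq M}+\zeta e^{ik\cdot a}\mathbf 1_{|k|>M},
\]
which is allowed in Proposition \ref{prop:low} with $s'=s-\kappa$. Choose $R_2$ so that $\|S_Kv\|_\infty\leq R_2-1$ for all $K$ whenever $\|v\|_{C^\sigma}\leq R$. Take $K$ dyadic with $K^{\sigma+3/2}\sim M^{\sigma/4}$. Apply Proposition \ref{prop:low}, with $(2T)^{1/4}R_2$ in place of $R$, at each point of an $n^{-p}$-net of the parameters $(\zeta,a,\theta,\theta')$. Here $p$ is large and fixed. The net has polynomial size, so the total exceptional probability is negligible.

Suppose that $\dist(\phi,G)\leq M^{-\sigma/2}$, and choose $v_0\in G$ with $\|\phi-v_0\|_2\leq2M^{-\sigma/2}$. Put $v(t)=\Phi(t)v_0$ on $[0,T]$ and $v(t)=v(2T-t)$ on $[T,2T]$. By \eqref{consist}, $v$ solves \eqref{traj} up to an error $O(n^{-\sigma})$.

Let $u$ be the trajectory associated with a point of the net. As long as $\|S_Ku\|_\infty\leq R_2$, we have $\|P_Nu\|_\infty\leq N^{-\sigma}$ for $N>K$, and so $\|u\|_\infty\leq R_2+1$. Then \eqref{gron} gives $\|u-v\|_2\lesssim M^{-\sigma/2}$, whence
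\[
\|S_K(u-v)\|_{C^\sigma}\lesssim K^{\sigma+3/2}M^{-\sigma/2}\lesssim M^{-\sigma/4}.
\]
This improves the bound on $\|S_Ku\|_\infty$ to $R_2-\frac12$. By continuity, $u$ exists on $[0,2T]$ and is bounded in $C^\sigma$ by a constant, which we call $R_1-1$.

For general parameters, compare with the nearest point of the net. As long as the trajectory is bounded by $R_1$ in $C^\sigma$, \eqref{gron} and Bernstein's inequality on $\cE_n$ show that the two trajectories differ by $O(n^{C-p})$ in $C^\sigma$. Here $C$ does not depend on $p$. For large $p$, a last continuity argument gives $Y\in\cO_\phi$.\qed

\begin{thebibliography}{99}
\bibitem{Bog} V. I. Bogachev, \emph{Gaussian measures}, Mathematical Surveys and Monographs 62, Amer. Math. Soc., 1998.
\bibitem{Bo} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993), 107--156.
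\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.
\bibitem{Br} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021), 8657--8697.
\bibitem{Coe} J. Coe, \emph{Singular evolution of Gaussian measures under energy-critical and supercritical nonlinear Schr\"odinger equations}, arXiv:2611.03065.
\bibitem{CT} J. Coe, L. Tolomeo, \emph{Sharp quasi-invariance threshold for the cubic Szeg\H o equation}, arXiv:2404.14950.
\bibitem{Cr} A. B. Cruzeiro, \emph{\'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983), 206--227.
\bibitem{DNY} Y. Deng, A. Nahmod, H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022), 539--686.
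\bibitem{IP} A. Ionescu, B. Pausader, \emph{The energy-critical defocusing NLS on $\T^3$}, Duke Math. J. 161 (2012), 1581--1612.
\bibitem{Kn1} A. Knezevitch, \emph{Transport of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, arXiv:2406.07116.
\bibitem{Kn2} A. Knezevitch, \emph{Qualitative quasi-invariance of low regularity Gaussian measures for the 1d quintic nonlinear Schr\"odinger equation}, arXiv:2502.17094.
\bibitem{NS} A. Nahmod, G. Staffilani, \emph{Almost sure well-posedness for the periodic 3D quintic nonlinear Schr\"odinger equation below the energy space}, J. Eur. Math. Soc. 17 (2015), 1687--1759.
\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Transport of Gaussian measures by the flow of the nonlinear Schr\"odinger equation}, Math. Ann. 378 (2020), 389--423.
\bibitem{ST} C. Sun, N. Tzvetkov, \emph{Quasi-invariance of Gaussian measures for the $3d$ energy critical nonlinear Schr\"odinger equation}, arXiv:2308.12758.
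\bibitem{ST2} C. Sun, N. Tzvetkov, \emph{Almost sure global nonlinear smoothing for the 2D NLS}, arXiv:2512.13088.
\bibitem{TV} L. Tolomeo, N. Visciglia, \emph{Quasi invariant Gaussian measures for the nonlinear Schr\"odinger equation on $\T^2$}, arXiv:2512.13113.
\bibitem{Tz} N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for one-dimensional Hamiltonian partial differential equations}, Forum Math. Sigma 3 (2015), e28.
\end{thebibliography}

\end{document}
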